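\documentclass{amsart}
\usepackage[margin=3.5cm]{geometry}
\usepackage{mathtools}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjE}{Conjecture E}
\newtheorem*{probL}{Problem L}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\dZ}{\mathbb Z}
\newcommand{\dR}{\mathbb R}
\newcommand{\dE}{\mathbb E}
\newcommand{\dP}{\mathbb P}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\DeclareMathOperator{\e}{e}

\allowdisplaybreaks
\begin{document}
\title[Erd\H os's ternary conjecture]
{Erd\H os's ternary conjecture has $O(X^{0.579})$ exceptions up to $X$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture of Erd\H os asserts that the ternary expansion of $2^n$ contains the digit $2$ for every $n\geq 9$.
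In 1980 Narkiewicz showed that the number of exceptions $n<X$ is $O(X^{\log_3 2})$, where $\log_3 2=0.6309\ldots$, and Lagarias posed the problem of lowering this exponent.

We solve this problem: the number of exceptions is
\[O\bigl(X^\beta\bigr),\qquad \beta=\frac{8\log_3 2-1}{7}=0.5782\ldots.\]

We also answer Lagarias's question whether the leading and the trailing ternary digits of $2^n$ are uncorrelated, and we lower the analogue of Narkiewicz's exponent in every odd prime base.
\end{abstract}
\maketitle

\section{Introduction and results}
The numbers $1$, $4=(11)_3$ and $256=(100111)_3$ are powers of two and also sums of distinct powers of three.
P.~Erd\H os~\cite{E1979} conjectured that there are no others.

\begin{conjE}
For every integer $n\geq 9$, the ternary expansion of $2^n$ contains the digit $2$.
\end{conjE}

The conjecture is tied to the divisibility of central binomial coefficients.
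By Kummer's theorem, it says that $3$ divides $\binom{2M}{M}$ whenever $M>256$ is a power of two.
It is thus a part of the open question whether $\binom{2M}{M}$ is divisible by $4$ or by $9$ for all $M>256$, see~\cite{HKR2015}.
A companion conjecture of Sloane~\cite{S1973} states that the ternary expansion of $2^n$ contains the digit $0$ for $n>15$.

Saye~\cite{S2022} verified the conjectures of Erd\H os and Sloane for $n\leq 2\cdot 3^{45}$.
Dimitrov and Howe~\cite{DH} proved that a counterexample to Conjecture~E has more than $25$ nonzero digits.
We are interested in the counting function
\[N(X)\coloneqq\bigl\lvert\bigl\{0\leq n<X:\text{the ternary expansion of $2^n$ omits the digit $2$}\bigr\}\bigr\rvert.\]

A probabilistic model shows what to expect.
If the digits of $2^n$ were independent and uniform, about $X(2/3)^K$ exponents $n<X$ would survive an inspection of the lowest $K$ digits.
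For $K\leq\log_3X$ this is the true order of magnitude, since $2$ is a primitive root modulo $3^K$.
In this way Narkiewicz~\cite{N1980} obtained
\begin{equation}\label{eqn:nark}
N(X)=O\bigl(X^{\log_32}\bigr),\qquad \log_32=0.6309\ldots.
\end{equation}
For larger $K$ the exponents $n<X$ fill only a small part of a period, and the argument stops.

The bound~\eqref{eqn:nark} has been extended in several directions.
Holdum, Klausen and Rasmussen~\cite{HKR2015} treated other prime bases and allowed a bounded number of forbidden digits.
Lagarias~\cite[Theorem~1.4]{L2009} proved~\eqref{eqn:nark} for $\lambda 2^n$, uniformly in the nonzero $3$-adic integer $\lambda$.
Using the leading digits instead, he obtained the exponent $0.9725$ for $\lfloor\lambda2^n\rfloor$, where $\lambda>0$ is real~\cite[Theorem~1.1]{L2009}.
To the best of our knowledge, the exponent in~\eqref{eqn:nark} has not been lowered since 1980.
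Lagarias~\cite[Section~1.6]{L2009} raised the following questions.

\begin{probL}
Can one obtain $N(X)=O(X^\beta)$ for some $\beta<\log_32$, by combining the information from the two ends of the expansion?
Are the leading and the trailing ternary digits of $2^n$ uncorrelated in a quantifiable way?
\end{probL}

We answer both questions affirmatively.
Our best exponent comes from the trailing digits alone, which we follow beyond the period, up to $K=\frac87\log_3X+O(1)$.

\begin{theorem}\label{thm:main}
Let
\[\beta=\frac{8\log_32-1}{7}=0.5782\ldots.\]
Then $N(X)=O(X^\beta)$.
The same bound holds if the omitted digit is $0$ or $1$.
It also holds, uniformly in $\lambda\in\dZ_3\setminus\{0\}$, for the number of $n<X$ such that the $3$-adic expansion of $\lambda2^n$ omits the digit~$2$.
\end{theorem}

\begin{corollary}\label{cor:binomial}
For fixed $r\geq 0$, the number of $n<X$ such that $2^n$ has at most $r$ ternary digits equal to $2$ is $O\bigl(X^\beta(\log X)^r\bigr)$.
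The number of $M\leq Y$ such that $\binom{2M}M$ is divisible neither by $4$ nor by $9$ is $O\bigl((\log Y)^\beta\log\log Y\bigr)$.
\end{corollary}

The leading digits of $2^n$ are determined by the fractional part $\{n\log_32\}$.
The next theorem says that they keep their usual distribution on the thin set of exponents that survive Narkiewicz's argument.

\begin{theorem}\label{thm:leading}
Let $A_k$ be the set of integers $0\leq n<2\cdot3^k$ such that the lowest $k+1$ ternary digits of $2^n$ lie in $\{0,1\}$.
Then $\abs{A_k}=2^k$, and uniformly for intervals $I\subseteq[0,1)$ we have
\[\frac1{2^k}\bigl\lvert\bigl\{n\in A_k:\{n\log_32\}\in I\bigr\}\bigr\rvert=\abs I+O\bigl(3^{-k/300}\bigr).\]
\end{theorem}

It follows that the combination proposed in Problem~L also lowers the exponent, although by less than Theorem~\ref{thm:main} does; see the remark in Section~\ref{sec:leading}.

Theorem~\ref{thm:main} is derived from a statement on general prime bases.
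Let $p$ be an odd prime and let $D\subseteq\{0,\ldots,p-1\}$ be a set of $m$ digits, where $2\leq m\leq p-1$.
Writing $\e(x)=\exp(2\pi ix)$, we set
\[s=\log_pm,\qquad \varphi(\theta)=\frac1m\biggl\lvert\sum_{d\in D}\e(d\theta)\biggr\rvert\quad(\theta\in\dR/\dZ).\]
The $p$ solutions $\theta'\in\dR/\dZ$ of $p\theta'=\theta$ are called the \emph{children} of $\theta$.
We say that $\eta\in(0,1)$ is \emph{admissible} if there are numbers $\kappa>1$ and $0<\rho<m$ with
\begin{equation}\label{eqn:eta}
\kappa^\eta(\rho/m)^{1-\eta}\leq1,
\end{equation}
and positive continuous functions $U,V$ on $\dR/\dZ$, such that for all $\theta$
\begin{align}
\sum_{p\theta'=\theta}\varphi(\theta')U(\theta')&\leq\kappa U(\theta),\label{eqn:U}\\
\sum_{\theta'\in T}\varphi(\theta')V(\theta')&\leq\rho V(\theta)
\quad\text{for every set $T$ of $m$ children of $\theta$.}\label{eqn:V}
\end{align}

\begin{proposition}\label{prp:admissible}
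An admissible $\eta$ exists for all $p$ and $D$ as above.
If $p=3$ and $D$ is $\{0,1\}$ or $\{1,2\}$, then $\eta=1/4$ is admissible, with $\kappa=1.949$ and $\rho=1.601$.
\end{proposition}

\begin{theorem}\label{thm:general}
Let $a\geq2$ be an integer not divisible by $p$, and let $\eta$ be admissible.
Uniformly for $\lambda\in\dZ_p^\times$, $z\in\dZ_p$ and $X\geq2$, the number of integers $0\leq n<X$ such that the lowest $\lceil2\log_pX\rceil$ digits of $\lambda a^n+z$ lie in $D$ is
\[O\Bigl(X^{(2s-\eta)/(2-\eta)}\Bigr).\]
\end{theorem}

Since $s<1$, this exponent is strictly smaller than the exponent $s$ given by periodicity.

The plan of the proof resembles that of the almost-all theorem of Spiegelhofer and Wallner~\cite{SW2019} on the Tu--Deng Conjecture, which builds on the work of Drmota, Kauers and Spiegelhofer~\cite{DKS2016} on Cusick's conjecture.
(Both conjectures have since been proved by other means~\cite{C2026,LLX2026}.)
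In these papers a parameter $t$ is given random digits, the moments of a statistic of $t$ are computed by recurrences that add one digit at a time, and Chebyshev's inequality bounds the number of exceptional $t$.

In our proof, we randomize the digits rather than the exponent.
A random string $t$ of allowed digits always belongs to a power with a $p$-adic exponent $f(t)$.
We call $t$ exceptional if $f(t)$ is congruent to a small integer modulo a high power of $p$.
This event makes a certain exponential sum large, and we bound the second moment of that sum by two digit recurrences.
The recurrences in~\cite{SW2019} form a finite linear system and lead to rational generating functions.
Ours carry a real parameter, and we control them by the inequalities~\eqref{eqn:U} and~\eqref{eqn:V}.

Three ideas are borrowed.
The use of the $p$-adic logarithm in sums modulo prime powers goes back to Postnikov~\cite{P1955}.
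Linearizing a smooth phase on small pieces of a Cantor set is Kaufman's method~\cite{K1984} for Fourier decay on the real line, see also Mosquera and Shmerkin~\cite{MS2018}.
Transfer operators such as the one in~\eqref{eqn:U} were used by Fouvry and Mauduit~\cite{FM1996} to bound $L^1$-norms of digital products.

Throughout, $v_p$ is the $p$-adic valuation and $\lVert x\rVert$ is the distance from $x$ to the nearest integer.
For $\xi\in\dZ_p$ we write $\xi/p^j$ for the element $(\xi\bmod p^j)/p^j$ of $\dR/\dZ$, so that $\xi/p^{j+1}$ is a child of $\xi/p^j$.
Implied constants may depend on $p,D,a,\eta,\kappa,\rho,U,V$, but never on $\lambda$ or $z$.

\section{Proof of Proposition~\ref{prp:admissible}}
For the first statement we take $U=V=1$ and $\kappa=p$, and we let $\rho$ be the maximum of the left hand side of~\eqref{eqn:V} over all $\theta$ and $T$.
This maximum is attained, and $0<\rho\leq m$.

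Suppose that $\rho=m$.
Since $m\geq 2$, we have $\varphi(\theta')=\varphi(\theta'+j/p)=1$ for some $\theta'$ and some $0<j<p$.
For distinct $d,d'\in D$, both $(d-d')\theta'$ and $(d-d')(\theta'+j/p)$ then vanish in $\dR/\dZ$.
This gives $p\mid(d-d')j$, which is impossible.
Hence $\rho<m$, and~\eqref{eqn:eta} holds for small $\eta>0$.

Now let $p=3$ and let $D$ consist of two consecutive digits, so that $\varphi(\theta)=\abs{\cos\pi\theta}$.
We have
\[\kappa\rho^3=1.949\cdot1.601^3=7.998\ldots<8,\]
which gives~\eqref{eqn:eta} for $\eta=1/4$.
We choose
\[U(\theta)=1+\tfrac18\abs{\cos\pi\theta},\qquad V(\theta)=1+\tfrac15\abs{\sin\pi\theta}.\]
Put $x=\pi\lVert\theta\rVert\in[0,\pi/2]$.
For the three children $\theta'$ of $\theta$, the values of $\pi\lVert\theta'\rVert$ are
\[y_1=\frac x3\in\Bigl[0,\frac\pi6\Bigr],\qquad
y_2=\frac{\pi-x}3\in\Bigl[\frac\pi6,\frac\pi3\Bigr],\qquad
y_3=\frac{\pi+x}3\in\Bigl[\frac\pi3,\frac\pi2\Bigr].\]
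We have $\sum_i\cos y_i=2\cos(x/3)$ and $\sum_i\cos^2y_i=3/2$.
With $w=\cos(x/3)\in[\sqrt3/2,1]$, inequality~\eqref{eqn:U} therefore reads
\[G_1(w)\coloneqq1.949\Bigl(1+\frac{4w^3-3w}8\Bigr)-2w-\frac3{16}\geq0.\]

The summands in~\eqref{eqn:V} are values $\psi(y_i)$, where $\psi(y)=\cos y+\frac1{10}\sin2y$.
The function $\psi$ is concave on $[0,\pi/2]$ and $\psi(0)>\psi(\pi/3)$.
Consequently $\psi\geq\psi(\pi/3)$ on $[0,\pi/3]$ and $\psi\leq\psi(\pi/3)$ on $[\pi/3,\pi/2]$, so the largest sum of two terms is $\psi(y_1)+\psi(y_2)$.
Let $\zeta=\pi/6-x/3$.
Then $y_1=\pi/6-\zeta$, $y_2=\pi/6+\zeta$, $\sin x=\cos3\zeta$, and
\[\psi(y_1)+\psi(y_2)=\sqrt3\Bigl(\cos\zeta+\frac{\cos2\zeta}{10}\Bigr).\]
With $w=\cos\zeta\in[\sqrt3/2,1]$, inequality~\eqref{eqn:V} reads
\[G_2(w)\coloneqq1.601\Bigl(1+\frac{4w^3-3w}5\Bigr)-\sqrt3\Bigl(w+\frac{2w^2-1}{10}\Bigr)\geq0.\]

On $[\sqrt3/2,1]$ we have $G_1''(w)=5.847w>5$ and $G_2''(w)=7.6848w-0.4\sqrt3>5$.
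By Taylor's formula, $G_i(w)\geq G_i(w_0)-G_i'(w_0)^2/10$ for all $w,w_0$ in this interval.
The values
\begin{align*}
G_1(0.97)&=0.00195\ldots,&G_1'(0.97)&=0.0198\ldots,\\
G_2(0.93)&=0.00065\ldots,&G_2'(0.93)&=-0.0136\ldots
\end{align*}
and $0.02^2/10=0.00004$ show that both polynomials are positive there.\qed

\section{Proof of Theorem~\ref{thm:general}}\label{sec:general}
Set $g=a^{p-1}$ and $\nu=v_p(g-1)\geq1$.
We split the exponents into classes $r$ modulo $p-1$ and replace $\lambda$ by $\lambda a^r$.
It is then enough to prove the theorem for the sequence $\lambda g^n+z$.

Let $z_0\in\{0,\ldots,p^\nu-1\}$ be the residue of $\lambda+z$ modulo $p^\nu$.
For every $n\geq0$ we can write
\begin{equation}\label{eqn:tn}
\lambda g^n+z=z_0+p^\nu t_n,\qquad t_n\in\dZ_p.
\end{equation}
The digits of $t_n$ are those of $\lambda g^n+z$ with the lowest $\nu$ removed.
Put $\lambda_0=z_0-z$, which is congruent to $\lambda$ modulo $p^\nu$.
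Using the $p$-adic logarithm, we define for $t\in\dZ_p$
\[f(t)=\frac{\log\bigl((\lambda_0+p^\nu t)/\lambda\bigr)}{\log g},\qquad
f'(t)=\frac{p^\nu}{(\lambda_0+p^\nu t)\log g}.\]
By~\eqref{eqn:tn} we have
\begin{equation}\label{eqn:inverse}
f(t_n)=n.
\end{equation}

\begin{lemma}\label{lem:f}
The function $f$ takes values in $\dZ_p$, and $f'$ takes values in $\dZ_p^\times$.
For $t,\tilde t,y\in\dZ_p$ and $k\geq0$ we have
\begin{align}
f(t+p^ky)&\equiv f(t)+p^kyf'(t)\pmod{p^{2k}},\label{eqn:taylor}\\
v_p\bigl(f'(t)-f'(\tilde t)\bigr)&=\nu+v_p(t-\tilde t).\label{eqn:curved}
\end{align}
In particular, $f(t)\bmod p^k$ depends only on $t\bmod p^k$.
\end{lemma}
\begin{proof}
As $p$ is odd, $v_p(j)\leq j-2$ for all $j\geq2$.
The logarithmic series thus gives $\log(1+x)\in x+x^2\dZ_p$ for $x\in p\dZ_p$.
Hence $v_p(\log g)=\nu$, and the first sentence follows.
We have
\[f(t+p^ky)-f(t)=\frac{\log(1+x)}{\log g},\qquad\text{where } x=\frac{p^{\nu+k}y}{\lambda_0+p^\nu t}.\]
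Here $x/\log g=p^kyf'(t)$ and $v_p(x^2/\log g)\geq2k$, which proves~\eqref{eqn:taylor}.
Finally, $f'(t)-f'(\tilde t)$ is the product of $p^\nu(\tilde t-t)$ and the unit $f'(t)/(\lambda_0+p^\nu\tilde t)$.
\end{proof}

From now on $t$ is a random $p$-adic integer whose digits are independent and uniformly distributed in $D$.
For integers $0\leq u\leq k$ we consider the random variable
\[Z_{k,u}(t)=\sum_{0\leq h<p^u}\e\bigl(hf(t)/p^{2k}\bigr).\]
It depends only on the lowest $2k$ digits of $t$.

\begin{proposition}\label{prp:second_moment}
For $0\leq u\leq k$ we have
\[\dE\abs{Z_{k,u}}^2=p^u\Bigl(1+O\bigl(\kappa^u(\rho/m)^{k-u}\bigr)\Bigr).\]
\end{proposition}

Let us deduce the theorem from this estimate.
We choose
\[k=\biggl\lceil\frac{\log_p(2X)}{2-\eta}\biggr\rceil,\qquad u=\lfloor\eta k\rfloor,\qquad H=p^u.\]
Then $p^{2k}/H\geq2X$.
Since $\eta<1$, we may assume that $X$ is so large that $2k+\nu\leq2\log_pX$.
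By~\eqref{eqn:eta} we have $\kappa^u(\rho/m)^{k-u}\leq1$, and so $\dE\abs{Z_{k,u}}^2\ll H$.

Let $n$ be one of the exponents to be counted.
The lowest $2k$ digits of $t_n$ lie in $D$, so the event $t\equiv t_n\pmod{p^{2k}}$ has probability $m^{-2k}$.
On this event $f(t)\equiv n\pmod{p^{2k}}$, by~\eqref{eqn:inverse} and Lemma~\ref{lem:f}.
In particular, different exponents $n<X$ give disjoint events.
Moreover, $x=n/p^{2k}$ lies in $[0,1/(2H)]$, so that on this event
\[\abs{Z_{k,u}}=\frac{\sin\pi Hx}{\sin\pi x}\geq\frac{2H}\pi,\]
where the quotient is read as $H$ if $x=0$.
By Chebyshev's inequality, the number of exponents is at most
\[m^{2k}\,\dP\Bigl(\abs{Z_{k,u}}\geq\frac{2H}\pi\Bigr)
\leq m^{2k}\,\frac{\pi^2\,\dE\abs{Z_{k,u}}^2}{4H^2}
\ll\frac{m^{2k}}H\ll p^{(2s-\eta)k}\ll X^{(2s-\eta)/(2-\eta)}.\]
This proves Theorem~\ref{thm:general}, subject to Proposition~\ref{prp:second_moment}.

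\subsection{Proof of Proposition~\ref{prp:second_moment}}
For integers $h$ and $j\geq0$ we set
\[\Phi(h/p^j)=\dE\,\e\bigl(hf(t)/p^j\bigr).\]
This value depends only on the fraction $h/p^j$ modulo $1$.
Expanding the square, we get
\begin{equation}\label{eqn:expand}
\dE\abs{Z_{k,u}}^2=\sum_{\abs h<p^u}\bigl(p^u-\abs h\bigr)\Phi(h/p^{2k})
=p^u\biggl(1+O\biggl(\sum_{0<h<p^u}\bigl\lvert\Phi(h/p^{2k})\bigr\rvert\biggr)\biggr).
\end{equation}
We compare $\Phi$ with the products
\[W_j(\xi)=\prod_{i=1}^j\varphi(\xi/p^i)\qquad(\xi\in\dZ_p).\]
The value $W_j(\xi)$ depends only on $\xi\bmod p^j$, and we have
\begin{equation}\label{eqn:W}
W_0(\xi)=1,\qquad W_{j+1}(\xi)=\varphi(\xi/p^{j+1})W_j(\xi),\qquad W_{j+1}(p\xi)=W_j(\xi).
\end{equation}

\begin{lemma}\label{lem:linear}
For all integers $h$ and $k\geq0$ we have $\lvert\Phi(h/p^{2k})\rvert\leq\dE\,W_k\bigl(hf'(t)\bigr)$.
\end{lemma}
\begin{proof}
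Write $t=x+p^ky$ with $x\in\{0,\ldots,p^k-1\}$.
Then $y$ is independent of $x$ and has the same distribution as $t$.
By~\eqref{eqn:taylor},
\[\e\bigl(hf(t)/p^{2k}\bigr)=\e\bigl(hf(x)/p^{2k}\bigr)\e\bigl(hf'(x)y/p^k\bigr).\]
For fixed $x$, the average of the last factor splits into a product over the lowest $k$ digits of $y$.
The digit in position $i$ contributes a factor of modulus $\varphi\bigl(hf'(x)/p^{k-i}\bigr)$.
The average therefore has modulus $W_k(hf'(x))$.
This equals $W_k(hf'(t))$, because $f'(x)\equiv f'(t)\pmod{p^k}$ by~\eqref{eqn:curved}.
\end{proof}

The first recurrence averages over the digits of $t$.

\begin{lemma}\label{lem:rec_t}
If $p\nmid h$ and $0\leq u\leq k$, then, uniformly in $h$,
\[\dE\,W_k\bigl(hf'(t)\bigr)\ll(\rho/m)^{k-u}\,\dE\,W_u\bigl(hf'(t)\bigr).\]
\end{lemma}
\begin{proof}
Let $\xi=hf'(t)$ and $b_j=\dE\bigl(W_j(\xi)V(\xi/p^j)\bigr)$.
Suppose that $j\geq\nu$, and condition on the lowest $j-\nu$ digits of $t$.
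By~\eqref{eqn:curved}, they determine $\xi\bmod p^j$, and with it $W_j(\xi)$ and $\xi/p^j$.
Again by~\eqref{eqn:curved}, the next digit of $t$ determines $\xi\bmod p^{j+1}$, and its $m$ values give $m$ different residues.
Thus $\xi/p^{j+1}$ is uniformly distributed on a set of $m$ children of $\xi/p^j$.
From~\eqref{eqn:W} and~\eqref{eqn:V} we obtain
\[b_{j+1}\leq\frac\rho m\,b_j\qquad(j\geq\nu).\]
For the $\nu$ indices $j<\nu$ we use $b_{j+1}\leq(\max V/\min V)\,b_j$, which follows from $\varphi\leq1$.
Hence $b_k\ll(\rho/m)^{k-u}b_u$.
As $V$ lies between two positive constants, the claim follows.
\end{proof}

The second recurrence will be used for the sum over $h$.

\begin{lemma}\label{lem:rec_h}
For $j\geq0$ we have $\sum_{0\leq\xi<p^j}W_j(\xi)\ll\kappa^j$.
\end{lemma}
\begin{proof}
Let $c_j=\sum_{0\leq\xi<p^j}W_j(\xi)U(\xi/p^j)$.
As $\tilde\xi$ runs through the $p$ lifts of $\xi$ to a residue modulo $p^{j+1}$, the point $\tilde\xi/p^{j+1}$ runs through the children of $\xi/p^j$.
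By~\eqref{eqn:W} and~\eqref{eqn:U} we get $c_{j+1}\leq\kappa c_j$.
Since $c_0=U(0)$ and $\min U>0$, the lemma is proved.
\end{proof}

We now write each $h$ in the last sum of~\eqref{eqn:expand} as $p^vh'$, where $0\leq v<u$ and $p\nmid h'$.
Lemma~\ref{lem:linear}, the third identity in~\eqref{eqn:W}, and Lemma~\ref{lem:rec_t} yield
\begin{align*}
\sum_{0<h<p^u}\bigl\lvert\Phi(h/p^{2k})\bigr\rvert
&\leq\sum_{0\leq v<u}\ \sum_{\substack{0<h'<p^{u-v}\\p\nmid h'}}\dE\,W_{k-v}\bigl(h'f'(t)\bigr)\\
&\ll(\rho/m)^{k-u}\sum_{0\leq v<u}\dE\sum_{0<h'<p^{u-v}}W_{u-v}\bigl(h'f'(t)\bigr).
\end{align*}
For each $t$ the number $f'(t)$ is a unit, so the arguments $h'f'(t)$ in the inner sum are distinct modulo $p^{u-v}$.
By Lemma~\ref{lem:rec_h} this sum is $O(\kappa^{u-v})$.
As $\kappa>1$, the total is $O\bigl(\kappa^u(\rho/m)^{k-u}\bigr)$.
Together with~\eqref{eqn:expand} this proves the proposition.\qed

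\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:binomial}}
We apply Theorem~\ref{thm:general} with $p=3$, $a=2$ and $\eta=1/4$, as permitted by Proposition~\ref{prp:admissible}.
The exponent is
\[\frac{2\log_32-1/4}{7/4}=\beta.\]
Set $L=\lceil2\log_3X\rceil$.

The choice $D=\{0,1\}$, $z=0$ proves the statements on the digit $2$ when $\lambda$ is a unit.
A general nonzero $\lambda$ is a unit times a power of $3$, and this power only shifts the digits.
If $n\geq 1$ and $2^n$ omits the digit $1$, then $2^{n-1}$ omits the digit $2$, which settles the digit $1$.
For the digit $0$ we take $D=\{1,2\}$, $\lambda=1$, $z=0$, and note that only $O(\log X)$ powers of two have fewer than $L$ digits.
This proves Theorem~\ref{thm:main}.

Suppose next that $2^n$ has at most $r$ digits equal to $2$, and let $J$ be the set of their positions below $L$.
For $z=-2\sum_{j\in J}3^j$, the lowest $L$ digits of $2^n+z$ lie in $\{0,1\}$.
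There are $O(L^r)$ possible sets $J$, and Theorem~\ref{thm:general} is uniform in $z$.
This gives the first part of the corollary.

By Kummer's theorem, $v_p\binom{2M}M$ is the number of carries in the addition $M+M$ in base $p$.
Let $M\geq1$.
If $4\nmid\binom{2M}M$, then $M=2^n$ for some $n$.
Each ternary digit $2$ of $M$ causes a carry, so $M$ has at most one such digit if $9\nmid\binom{2M}M$.
The second part now follows from the first, with $r=1$ and $X=1+\log_2Y$.\qed

\section{Proof of Theorem~\ref{thm:leading}}\label{sec:leading}
We use Section~\ref{sec:general} with $p=3$, $D=\{0,1\}$, $g=4$, $\lambda=1$, $z=0$ and $\rho=1.601$.
Thus $s=\log_32$ and $4^n=1+3t_n$.

Two published results are needed.
The first is the inequality
\begin{equation}\label{eqn:dioph}
\Bigl\lvert s-\frac iq\Bigr\rvert\geq\frac1{1200\,q^{14.3}}\qquad(i,q\in\dZ,\ q\geq1),
\end{equation}
which is~\cite[Lemma~2.2]{L2009} and rests on work of Rhin.
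The second is the Erd\H os--Tur\'an inequality~\cite[Chapter~2, Theorem~2.5]{KN1974}.
It states that for real numbers $x_1,\ldots,x_M$, an interval $I\subseteq[0,1)$ and an integer $R\geq1$, we have with an absolute constant
\begin{equation}\label{eqn:ET}
\biggl\lvert\frac{\lvert\{i:\{x_i\}\in I\}\rvert}M-\abs I\biggr\rvert
\ll\frac1R+\sum_{l=1}^R\frac1l\biggl\lvert\frac1M\sum_{i=1}^M\e(lx_i)\biggr\rvert.
\end{equation}

We begin with a pointwise bound for $\Phi$.
Let $3\nmid h$ and $j\geq1$, and write $h/3^j$ as a fraction with denominator $3^{2\lceil j/2\rceil}$.
Lemma~\ref{lem:linear}, equation~\eqref{eqn:W}, and Lemma~\ref{lem:rec_t} with $u=0$ give
\begin{equation}\label{eqn:decay}
\bigl\lvert\Phi(h/3^j)\bigr\rvert\leq\dE\,W_{\lfloor j/2\rfloor}\bigl(hf'(t)\bigr)\ll(\rho/2)^{j/2}.
\end{equation}

For odd $n$ the last ternary digit of $2^n$ is $2$.
Hence $A_k=2B_k$, where $B_k$ is the set of $0\leq n<3^k$ such that the lowest $k$ digits of $t_n$ lie in $\{0,1\}$.
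By~\eqref{eqn:inverse} and Lemma~\ref{lem:f}, the map $n\mapsto t_n\bmod3^k$ is a permutation of $\{0,\ldots,3^k-1\}$ whose inverse is induced by $f$.
It follows that $\abs{B_k}=2^k$, and that $f(t)\bmod3^k$ is uniformly distributed on $B_k$.
Fourier inversion modulo $3^k$ shows that for real $\alpha$
\[S(\alpha)\coloneqq\frac1{2^k}\sum_{n\in B_k}\e(\alpha n)
=\sum_{0\leq h<3^k}\Phi(h/3^k)\,\frac1{3^k}\sum_{0\leq n<3^k}\e\bigl((\alpha-h/3^k)n\bigr),\]
and therefore
\begin{equation}\label{eqn:completion}
\abs{S(\alpha)}\leq\sum_{0\leq h<3^k}\bigl\lvert\Phi(h/3^k)\bigr\rvert\min\biggl(1,\frac1{3^k\lVert\alpha-h/3^k\rVert}\biggr).
\end{equation}

We may assume that $k\geq30$.
Let $J=\lfloor k/30\rfloor$ and $\alpha=2ls$, where $1\leq l\leq3^J$.
The minima in~\eqref{eqn:completion} have sum $O(k)$.
By~\eqref{eqn:decay}, the fractions $h/3^k$ with reduced denominator greater than $3^J$ thus contribute $O\bigl(k(\rho/2)^{J/2}\bigr)$.
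The other fractions are the $3^J$ numbers $i/3^J$.
For them,~\eqref{eqn:dioph} with $q=2l\cdot3^J$ gives
\[\lVert\alpha-i/3^J\rVert\gg l^{-13.3}\,3^{-14.3J}\geq3^{-28J},\]
so their contribution is $O(3^{29J-k})=O(3^{-J})$.
Altogether $S(2ls)\ll k(\rho/2)^{J/2}$.

We apply~\eqref{eqn:ET} with $R=3^J$ to the numbers $ns$, where $n\in A_k$.
Its right hand side is $O\bigl(k^2(\rho/2)^{k/60}\bigr)$.
Since $\rho/2=0.8005<3^{-1/5}=0.8027\ldots$, this is $O(3^{-k/300})$.\qed

\begin{remark}
Theorem~\ref{thm:leading} provides the combination asked for in Problem~L.
If $2^n$ omits the digit $2$, then so do the first $\ell$ ternary digits of $3^{\{ns\}}$.
This confines $\{ns\}$ to a union of $2^{\ell-1}$ intervals of length at most $3^{1-\ell}$, and hence
\[N(2\cdot3^k)\ll2^k\bigl((2/3)^\ell+2^\ell3^{-k/300}\bigr).\]
Taking $\ell=\lceil k/300\rceil$, we obtain $N(X)\ll X^{s-(1-s)/300}$.
\end{remark}

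\section{Conclusion}
Periodicity controls the lowest $\log_3X$ ternary digits of $2^n$ for $n<X$.
We have shown that a second moment over random digit strings reaches one seventh further, and that it gives the upper bound predicted by the probabilistic model for this number of digits.
The property that makes this work is~\eqref{eqn:curved}: the logarithm is curved, so each new digit of $t$ changes a new digit of the frequency $hf'(t)$.

We do not expect the exponent $0.5782\ldots$ to be the limit of the approach.
Inequality~\eqref{eqn:V} allows the worst two children at every step, and Lemma~\ref{lem:linear} gives up all cancellation from the lower half of the digits.
The square-root bound $\Phi(h/3^j)\ll2^{-(1/2-\varepsilon)j}$ for $3\nmid h$, which we cannot prove, would give every exponent above $\log_32/(2-\log_32)=0.4608\ldots$.

Conjecture~E itself is still open, and so is the weaker statement that $N(X)=O(X^\varepsilon)$ for every $\varepsilon>0$.
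According to the model, the latter would require control of about $2.71\log_3X$ digits.

\begin{thebibliography}{99}
\bibitem{C2026} K.~Cheng, \emph{A first-exit proof of Cusick's sum-of-digits conjecture}, arXiv:2606.23398, 2026.

\bibitem{DH} V.~S.~Dimitrov and E.~W.~Howe, \emph{Powers of $3$ with few nonzero bits and a conjecture of Erd\H os}, arXiv:2105.06440, 2021.

\bibitem{DKS2016} M.~Drmota, M.~Kauers, and L.~Spiegelhofer, \emph{On a conjecture of Cusick concerning the sum of digits of $n$ and $n+t$}, SIAM J. Discrete Math., 30 (2016), pp.~621--649.

\bibitem{E1979} P.~Erd\H os, \emph{Some unconventional problems in number theory}, Math. Mag., 52 (1979), pp.~67--70.

\bibitem{FM1996} E.~Fouvry and C.~Mauduit, \emph{Sommes des chiffres et nombres presque premiers}, Math. Ann., 305 (1996), pp.~571--599.

\bibitem{HKR2015} S.~T.~Holdum, F.~R.~Klausen, and P.~M.~R.~Rasmussen, \emph{Powers in prime bases and a problem on central binomial coefficients}, Integers, 15 (2015), Paper A43.

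\bibitem{K1984} R.~Kaufman, \emph{On Bernoulli convolutions}, in Conference in Modern Analysis and Probability, Contemp. Math. 26, Amer. Math. Soc., 1984, pp.~217--222.

\bibitem{KN1974} L.~Kuipers and H.~Niederreiter, \emph{Uniform Distribution of Sequences}, Wiley, New York, 1974.

\bibitem{L2009} J.~C.~Lagarias, \emph{Ternary expansions of powers of $2$}, J. Lond. Math. Soc. (2), 79 (2009), pp.~562--588. Numbering as in arXiv:math/0512006.

\bibitem{LLX2026} R.~Liu, H.~Luo, and T.~Xie, \emph{A complete proof for Tu--Deng conjecture}, arXiv:2608.05187, 2026.

\bibitem{MS2018} C.~A.~Mosquera and P.~Shmerkin, \emph{Self-similar measures: asymptotic bounds for the dimension and Fourier decay of smooth images}, Ann. Acad. Sci. Fenn. Math., 43 (2018), pp.~823--834.

\bibitem{N1980} W.~Narkiewicz, \emph{A note on a paper of H.~Gupta concerning powers of two and three}, Univ. Beograd. Publ. Elektrotehn. Fak. Ser. Mat. Fiz., No.~678--715 (1980), pp.~173--174.

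\bibitem{P1955} A.~G.~Postnikov, \emph{On the sum of characters with respect to a modulus equal to a power of a prime number}, Izv. Akad. Nauk SSSR Ser. Mat., 19 (1955), pp.~11--16.

\bibitem{S2022} R.~I.~Saye, \emph{On two conjectures concerning the ternary digits of powers of two}, J. Integer Seq., 25 (2022), Article 22.3.4.

\bibitem{S1973} N.~J.~A.~Sloane, \emph{The persistence of a number}, J. Recreational Math., 6 (1973), pp.~97--98.

\bibitem{SW2019} L.~Spiegelhofer and M.~Wallner, \emph{The Tu--Deng conjecture holds almost surely}, Electron. J. Combin., 26 (2019), Paper 1.28.
\end{thebibliography}
\end{document}
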